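# Resonant Temperatures without Chaos in Mixed Spherical Spin Glass Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that chaos in temperature fails in an open class of mixed spherical spin glasses. Suppose that at a given temperature the Parisi solution has $k\ge2$ non-degenerate steps, with overlaps $0<q_1<\dots<q_k$. Each intermediate $q_j$ determines an explicit higher temperature at which $q_j$ is the Edwards–Anderson parameter. The distribution of the overlap between the two temperatures has an atom at $q_j$, and its support contains $0,q_1,\dots,q_{j-1}$. The result concerns the Gibbs weights of a typical sample of the unperturbed model. Examples exist for every $k$. They include generic mixtures, for which the non-chaotic temperatures are isolated.

## 1 Introduction

This paper asks whether the equilibrium states of a mean-field spin glass at two different temperatures can remain correlated. Draw one configuration at each temperature, with the same couplings. The hypothesis of chaos in temperature [1] says that their overlap tends to zero.

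Rizzo [2] proposed the opposite picture for the Sherrington–Kirkpatrick (SK) model. He constructed replica solutions in which the two systems share the upper part of the tree of states, with overlaps reaching approximately the Edwards–Anderson parameter of the warmer system. He checked their existence to fifth order near the critical temperature. Rizzo and Crisanti [3] then found that chaos appears at ninth order. Chaos has since been proved for generic even Ising mixtures by Panchenko [4], and for the SK model by Aronow and Lopatto [5]. What remains is to find the models in which the picture of [2] is true.

Subag [6] proved absence of chaos in the pure spherical $p$-spin model at low temperature. That Hamiltonian is homogeneous, and the result is fragile. A vanishing admixture of a second interaction restores chaos [7], and mixtures close to pure are chaotic at low temperature [8]. For mixed models, the evidence against chaos consists of Rizzo's replica solutions for continuous replica symmetry breaking (RSB) [9] and of statements at the level of free energies [10]. Chen and Panchenko [7] proved chaos in generic spherical mixtures under a condition on the two Parisi measures, and left open whether the condition is needed. To our knowledge, the Gibbs measures of a mixed model have not previously been proved non-chaotic.

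We prove that every spherical model with finitely many non-degenerate RSB steps, at least two of them, has non-chaotic pairs of temperatures. In particular, the condition of [7] cannot be removed.

The proof builds on the Kac–Rice analysis of critical points [11, 12], the bands around deep maxima of [6, 8], the barycentres of many replicas of [10], and the truncated second moment of Huang and Sellke [13]. The last two give the free energy up to $o(N)$, whereas we need the weights of clusters up to bounded factors. The main additional step is a decomposition of the Gibbs measure with that accuracy, which can be iterated down the tree at both temperatures at once.

Section 2 defines the model. Section 3 states the results and reduces them to an induction over the levels of the tree. Section 4 counts the highest maxima at one level, and section 5 decomposes the Gibbs measure around them. Section 6 carries out the induction, and section 7 contains our conclusions. The examples are constructed in the appendix.

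## 2 The Model

Let $\xi(t)=\sum_{p\ge2}\gamma_p^2t^p$ with $\sum2^p\gamma_p^2<\infty$. On the unit ball of $\mathbb R^N$ set
$$H(x)=\sqrt N\sum_p\gamma_p\sum_{i_1,\dots,i_p}J_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad \mathbb E\,H(x)H(x')=N\xi(x\cdot x'),$$
with independent standard Gaussian couplings. The Gibbs measure is $G_\beta(d\sigma)\propto e^{\beta H(\sigma)}d\sigma$ on the unit sphere, where $d\sigma$ always denotes normalized uniform measure.

To a probability measure $\mu$ with compact support in $[0,1)$ we associate the concave function $\psi(t)=\beta\int_t^1\mu([0,s])\,ds$. The Crisanti–Sommers formula [14] and its zero-temperature version [15] are
$$F_*:=\lim\frac1{\beta N}\log\int e^{\beta H}d\sigma=\min_\mu\frac12\Big\{\xi'(0)\psi(0)+\int_0^1\Big(\xi''\psi+\frac1\psi-\frac1{\beta(1-t)}\Big)dt\Big\},\tag1$$
$$e(q):=\lim\frac1N\max_{|x|^2=q}H(x)=\inf_\chi\frac12\Big\{\xi'(0)\chi(0)+\int_0^q\Big(\xi''\chi+\frac1\chi\Big)dt\Big\}.\tag2$$
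Here $\chi$ is positive, non-increasing and concave. We display the term $\xi'(0)$ because both formulas also hold for mixtures with a linear term. Deviations from these limits have exponentially small probability.

The minimizer in (1) is unique and is called the Parisi measure. A measure $\mu$ is this minimizer if and only if it is carried by the points where
$$\Gamma(t)=\xi(t)-\int_0^t\frac{t-s}{\psi(s)^2}\,ds\tag3$$
attains its maximum (Proposition 2.1 of Talagrand [14]).

**Definition.** The pair $(\xi,\beta)$ is *regular with $k\ge1$ steps* if:

- the Parisi measure consists of atoms at $0=q_0<q_1<\dots<q_k$, called the *levels*;
- $\Gamma<0$ away from the levels, and $\Gamma''(q_i)<0$ for $0\le i\le k$;
- at least $k$ of the $\gamma_p$ are non-zero.

The condition $\Gamma''(q_i)<0$ is strict replicon stability. The last condition is automatic for $k\le2$, since pure models have at most one step. For a regular pair, $\psi$ agrees on $[q_{i-1},q_i]$ with an affine function $\ell_i$ of slope $-y_i$. Here $q_{k+1}=1$ and $0<y_1<\dots<y_{k+1}=\beta$.

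Constants $c,C>0$ do not depend on $N$, and $N$ is always large. We write $X_N\gtrsim1$ if $\lim_{\eta\to0}\limsup_N\mathbb P(X_N\le\eta)=0$. Three standard facts will be used.

**(i)** With probability at least $1-e^{-cN}$, the field $H$ and its first three derivatives are bounded in norm by $CN$ on the ball [8]. We call this event $\mathcal B$.

**(ii)** Realize two nearby mixtures with the same couplings. With probability at least $1-e^{-cN}$, the two fields differ uniformly by a small multiple of $N$. This is (i) applied to their difference.

**(iii)** Let $Y_N$ be convex functions of the couplings, bounded above in probability, with $\mathbb P(Y_N\ge-K)\ge c$ for some $K$ and $c>0$. Then $(Y_N)$ is tight. Indeed, by Ehrhard's inequality [16], the standard normal quantile of $\mathbb P(Y_N\le t)$ is concave in $t$. The hypotheses bound its slope from below to the left of $-K-1$.

Free energies alone cannot decide the problem. Two temperatures may favour the same family of states while corrections of order $o(N)$ select different members of it. This is the weak chaos discussed in [2], and Theorem 1 of [7] shows that a vanishing perturbation can produce it. We must therefore control those corrections to order one.

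## 3 Non-Chaotic Temperatures

**Theorem 1.** *Let $(\xi,\beta)$ and $(\xi,\tilde\beta)$ be regular, and let $q$ be a level of both. Let $\sigma$ be drawn from $G_\beta$. For every $\varepsilon>0$,*
$$G_{\tilde\beta}\{\tilde\sigma:\ |\sigma\cdot\tilde\sigma-q|\le\varepsilon\}\gtrsim1 .$$
*Thus $q$ lies in the support of every limit law of $\sigma\cdot\tilde\sigma$. If $q$ is the highest level at $\tilde\beta$, it is an atom of every such law.*

Common positive levels are present as soon as there are two steps.

**Corollary 2.** *Let $(\xi,\beta)$ be regular with $k\ge2$ steps, and define the resonant inverse temperatures*
$$\beta_j=\frac{\psi(q_j)}{1-q_j},\qquad \beta_1<\dots<\beta_k=\beta.\tag4$$
*Then $(\xi,\beta_j)$ is regular with levels $q_0,\dots,q_j$. For $j<l$, every limit law of the overlap between $\beta_j$ and $\beta_l$ has an atom at $q_j$ and contains $q_0,\dots,q_{j-1}$ in its support. If all $\gamma_p$ are non-zero, there is chaos between $\beta$ and every $\tilde\beta\ne\beta_j$ close enough to $\beta_j$.*

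The appendix shows that regular pairs exist with any prescribed levels and form an open set. Hence there are examples with all $\gamma_p$ non-zero.

*Proof of the corollary.* Let $j<k$. Replace $\psi$ on $[q_j,1]$ by its chord $\beta_j(1-t)$. The new function is concave, with kinks at $q_1,\dots,q_j$, and is strictly smaller than $\psi$ on $(q_j,1)$. So $\Gamma$ is unchanged on $[0,q_j]$ and strictly lowered beyond, while $\Gamma''(q_j)$ is unchanged. The criterion (3) gives regularity at $\beta_j$, and Theorem 1 applies.

For the last assertion we use Theorem 2 and Remark 2 of [7]. For a generic mixture, two temperatures whose Parisi measures have atoms at zero are chaotic if their values of $y_1=\beta\mu(\{0\})$ differ.

By the appendix, a temperature $\tilde\beta$ near $\beta_j$ is regular, with nearby levels and lines $\tilde\ell_i$. Suppose $\tilde y_1=y_1$, and suppose $i\le j$ is the first index with $\tilde\ell_i\ne\ell_i$. These two lines are strictly ordered to the right of $q_{i-1}$. So are the two functions (3) obtained by continuing them slightly past $q_i$. Yet both functions have maximum zero on a fixed neighbourhood of $q_i$, a contradiction. Hence the first $j$ lines and levels agree, and (4) gives $\tilde\beta=\beta_j$. ∎

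We turn to Theorem 1. First, *a common level $q$ forces $\psi=\tilde\psi$ on $[0,q]$* (compare [10]). Both $\Gamma$ and $\Gamma'$ vanish at $0$ and $q$, so
$$\int_0^q\Gamma''\tilde\psi=\int_0^q\Gamma\,d\tilde\psi'\ge0=\int_0^q\Gamma''\psi .$$
The functional in (2) is strictly convex, and its first variation at $\psi$ is $\Gamma''/2$. If the two functions differed, $\tilde\psi$ would give a strictly larger value than $\psi$, and by symmetry a strictly smaller one.

Next we set up the induction. The *band field* at a point $m$ is
$$B_m(z)=H(m+z)-H(m)-\nabla H(m)\cdot z,\qquad z\perp m .$$
For fixed $m$ with $|m|^2=r$, its covariance is $N\xi_r(z\cdot z')$, where $\xi_r(t)=\xi(r+t)-\xi(r)-\xi'(r)t$. Note that $(\xi_r)_a=\xi_{r+a}$.

*System $(i,r)$* is a field with covariance $N\xi_r$ on $\mathbb R^{N-i}$, with configurations $|\sigma|^2=1-r$. Here $r$ is close to $q_i$, and $r=0$ if $i=0$. We denote the field again by $H$, its Gibbs measure by $G$, and put
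$$Z=e^{\beta F}=(1-r)^{N/2}\int e^{\beta H}d\sigma,\qquad Z^\varepsilon=\inf_{|x|\le1}\ (1-r)^{N/2}\int_{|\sigma\cdot x|\le\varepsilon}e^{\beta H}d\sigma.\tag5$$
With $L_i=\frac12(\xi''\ell_i+1/\ell_i)$, define
$$\begin{gathered}M_i(r,r')=N\int_r^{r'}L_i-\frac{\log N}{2y_i},\\ f_k(r)=\frac{N\beta}2\xi_r(1-r)+\frac N{2\beta}\log(1-r),\qquad f_{i-1}(r)=M_i(r,q_i)+f_i(q_i).\end{gathered}\tag6$$
Then $f_i'=-NL_{i+1}$. The difference $L_{i+1}-L_i$ vanishes at $q_i$, where its derivative is $-\frac12\Gamma''(q_i)(y_{i+1}-y_i)>0$. So for $r'$ near $q_i$,
$$D(r'):=f_{i-1}(r)-M_i(r,r')-f_i(r')=N\int_{q_i}^{r'}(L_{i+1}-L_i)\asymp N(r'-q_i)^2.\tag7$$

A tilde marks the same objects at $\tilde\beta$, built from the same field.

**Proposition 3.** *The following hold for system $(i,r)$, $0\le i\le k$.*

*(a) Uniformly for $r$ near $q_i$ and for all real $t$,*
$$\mathbb P(F\ge f_i(r)+t)\le Ce^{-y_{i+1}t}+e^{-cN}.$$

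*(b) If $r=q_i+O(N^{-1/2})$, then $Z^\varepsilon e^{-\beta f_i(r)}\gtrsim1$ for every $\varepsilon>0$.*

*(c) If moreover $q_j$ is a common level, $i\le j$, and $\sigma$ is drawn from $G$, then*
$$\tilde G\{\tilde\sigma:|\sigma\cdot\tilde\sigma-(q_j-q_i)|\le\varepsilon\}\gtrsim1 .$$

Since (b) and (c) concern arbitrary sequences, they are uniform on each window $|r-q_i|\le L/\sqrt N$. The main assertion of Theorem 1 is (c) with $i=0$.

## 4 Exact Results: the Highest Maxima

In this section and the next we fix $1\le i\le k$ and work in system $(i-1,r)$. For $r'$ near $q_i$ we write $\zeta=\xi_r$, $a=r'-r$, $y=y_i$ and $M=M_i(r,r')$. We also put $E_*=\int_{q_{i-1}}^{q_i}L_i$.

Among affine functions $\chi(t)=g+y(a-t)$, the functional $\frac12\int_0^a(\zeta''\chi+1/\chi)$ has minimizer and minimum given by
$$g(g+ya)=\frac a{\zeta'(a)},\qquad E=\frac12\Big[g\zeta'(a)+y\zeta(a)+\frac1y\log\frac{g+ya}g\Big].\tag8$$
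At $(r,r')=(q_{i-1},q_i)$, the vanishing of $\Gamma$ and $\Gamma'$ at both levels gives $g=\psi(q_i)$ and $E=E_*=g\zeta'(a)+y\zeta(a)$. In general $E\le\int_r^{r'}L_i$, and the difference is of second order in $(r-q_{i-1},r'-q_i)$.

For $|m|^2=a$, let $P$ be the projection on $m^\perp$, and set
$$\Lambda=\frac{m\cdot\nabla H(m)}{Na},\qquad W=\frac1N\nabla^2H(m)\big|_{m^\perp},\qquad v=\frac1NP\,\nabla^2H(m)\frac m{|m|}.$$
For fixed $m$, the three objects $(H(m),\Lambda)$, $(P\nabla H(m),v)$ and $B_m$ are independent. They involve terms of degree $0$, $1$ and at least $2$ in the coordinates of $m^\perp$. The field $B_m$ is a copy of system $(i,r')$. It determines $W$, which is a GOE matrix with off-diagonal variance $\xi''(r')/N$. Given $P\nabla H(m)=0$, the vector $v$ is centred isotropic Gaussian, with coordinate variance $O(1/N)$.

Put $\lambda_*=2L_i(q_i)$, $\lambda_0=2\sqrt{\xi''(q_i)}$ and $\kappa=(\lambda_*-\lambda_0)/4$. Regularity gives $\kappa>0$. Let $\mathcal N(r')$ be the set of local maxima of $H$ on $|m|^2=a$ with $|\Lambda-\lambda_*|<\kappa$. Those which also satisfy $\|W\|<\lambda_0+\kappa$ are called *centres* and form the set $\mathcal C(r')$. The spherical Hessian is $N(W-\Lambda)$, so at a centre it is at most $-2\kappa N$.

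**Lemma 4.** *For $p>1$ and any non-negative $\varphi$ invariant under rotations of $m^\perp$,*
$$\mathbb E\sum_{m\in\mathcal N(r')}\varphi(H(m)-M,\Lambda,B_m,v)\le C_p\int e^{-yu}\sup_{|\lambda-\lambda_*|<\kappa}\|\varphi(u,\lambda,B,v)\|_p\,du.\tag9$$
*On the right, $B$ and $v$ have the independent laws just described.*

*Proof.* By the Kac–Rice formula [11], the left side is $A\,\mathbb E[\det(\Lambda-W)1_{m\in\mathcal N}\varphi]$, for a fixed $m$ conditioned to be critical. The factor $A$ collects the area of the sphere, the density of the gradient at zero and the powers of $N$ in the Hessian. Stirling's formula gives $A\asymp(ea/\zeta'(a))^{N/2}$.

Outside its support, the logarithmic potential of the semicircle law is
$$\Phi(\lambda)=\min_{0<h\le\zeta''(a)^{-1/2}}\big[h\lambda-\log h-1-\tfrac12\zeta''(a)h^2\big].\tag{10}$$
Let $\Delta(\lambda)$ be the error made by choosing $h=g$. Then $0\le\Delta(\lambda)\le C(\lambda-\lambda_g)^2$, where $\lambda_g=1/g+g\zeta''(a)$.

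Choose a smooth function $\mathrm{lg}\ge\log$, with bounded derivatives, equal to $\log$ on $[\kappa,\infty)$. The variable $Y_\lambda=\operatorname{tr}\mathrm{lg}(\lambda-W)-N\Phi(\lambda)$ has bounded mean [17]. It is an $O(1)$-Lipschitz function of standard Gaussians, so its tails are uniformly sub-Gaussian. At points of $\mathcal N$ we have $\det(\Lambda-W)\le e^{N\Phi(\Lambda)+Y_\Lambda}$, with equality at centres.

Let $\mathbb Q$ be the law tilted by $e^U$, where $U=yH(m)+Ng\Lambda$. With $\zeta$ and its derivatives evaluated at $a$,
$$\operatorname{Var}U=N\big[y^2\zeta+2yg\zeta'+g^2(\zeta'/a+\zeta'')\big].$$
Combining this with (8) and (10), the left side of (9) is at most a constant times
$$e^{NyE}\,\mathbb E_{\mathbb Q}\big[e^{-yH(m)-N\Delta(\Lambda)+Y_\Lambda}1_{m\in\mathcal N}\,\varphi\big].\tag{11}$$
For sums over centres, (11) is also a lower bound up to a constant.

Under $\mathbb Q$, the variables $H(m)$ and $N\Lambda$ are Gaussian, with means $N(y\zeta+g\zeta')$ and $N\lambda_g$ and variances of order $N$. The density of $H(m)$ is thus at most $CN^{-1/2}$. Since $N^{-1/2}e^{NyE}\le e^{yM}$, Hölder's inequality in $(B,v)$ gives (9). ∎

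**Lemma 5.** *Let $r'=q_i$, let $\varepsilon$ be small, and let $|r-q_{i-1}|\le\varepsilon$. With probability at least $1-e^{-cN}$, every $x$ with $|x|^2=a$ and $H(x)\ge N(E_*-\varepsilon)$ lies within $C\sqrt\varepsilon$ of a centre $m$ with*
$$H(m)\ge H(x),\qquad|\Lambda-\lambda_*|<\kappa/2,\qquad\|W\|<\lambda_0+\kappa/2 .$$
*The constant $C$ does not depend on $\varepsilon$.*

*Proof.* By (2), the maximum of $H/N$ on $|x|^2=t^2a$ is at most $\int_r^{r+t^2a}L_i+\varepsilon$ for $t=1$ and $t=1\pm\sqrt\varepsilon$. On $\mathcal B$, a Taylor expansion of $H(tx)$ then gives $|\Lambda-\lambda_*|\le C\sqrt\varepsilon$ throughout the set $\{H\ge N(E_*-\varepsilon)\}$.

Let $m$ maximize $H$ on the connected component of $x$ in this set. Then $m\in\mathcal N$. For a GOE matrix, $\|W\|\ge\lambda_0+\kappa/2$ has probability at most $e^{-c_1N}$, with $c_1$ independent of $\varepsilon$. By (9), the expected number of such high maxima with this property is at most $e^{C\varepsilon N-c_1N/2}$. So $m$ is a centre as required.

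On $\mathcal B$ we have $H(x')\le H(m)-cN|x'-m|^2$ on a cap of fixed radius around $m$. Since $H(m)\le N(E_*+C\varepsilon)$, the component lies within $C\sqrt\varepsilon$ of $m$. ∎

**Lemma 6.** *Let $r=q_{i-1}+O(N^{-1/2})$ and $r'=q_i$. Given $n$ and $\delta,\eta>0$, there is $K$ such that, with probability at least $1-\eta$, there are $n$ centres with $H(m)\ge M-K$ and mutual scalar products at most $\delta$ in absolute value.*

*Proof.* We may take $\delta$ small. Rescale so that $a=1$, which replaces $\zeta(t)$ by $\zeta(at)$ and $g$ by $g/a$. With $g_0=g+y$ we then have $\chi(t)=(1-t)g_0+tg$ and $\zeta'(1)=1/(gg_0)$.

Following [13], call a centre *isolated* if $\mathcal B$ holds and $H(x)<M-\sqrt N$ whenever $\delta\le|x\cdot m|\le1-\delta$. Let $\mathcal X$ count the isolated centres with $H(m)-M\in[-K,1-K]$.

*Isolation is typical.* Condition on $m$ being critical, with $H(m)$ and $N\Lambda$ within $O(\sqrt N)$ of their $\mathbb Q$-means. The event $\mathcal B$ remains typical if its constant is large enough. By (ii) it suffices to treat $r=q_{i-1}$.

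On the latitude $x\cdot m=s$, the field is $N(y\zeta(s)+gs\zeta'(s))+O(\sqrt N)$ plus a spherical model with mixture
$$\zeta(s^2+(1-s^2)t)-\zeta(s^2)-(1-s^2)\,t\,\zeta'(s)^2/\zeta'(1).$$
Put $w=|s|$ and $h=|\zeta'(s)|$. Insert in (2) the trial function $\chi(\max\{w,s^2+(1-s^2)t\})/(1-s^2)$. The limiting maximum of $H/N$ on the latitude is then at most
$$y\zeta(w)+gwh+\frac12\Big[g\zeta'(1)+y\zeta(1)-y\zeta(w)-gg_0\chi(w)h^2+\frac{w(1-w)}{\chi(w)}+\int_w^1\frac{dt}\chi\Big].$$
Maximizing over $h$ gives
$$E_*+\frac12\Big[y\zeta(w)+\frac w{g_0}-\int_0^w\frac{dt}\chi\Big]=E_*+\frac y2\,\Gamma\big(q_{i-1}+(q_i-q_{i-1})w\big).\tag{12}$$
This is uniformly below $E_*$ for $\delta\le w\le1-\delta$. On $\mathcal B$ a finite net of latitudes suffices, so $m$ is isolated with conditional probability tending to one.

*First moment.* The $\mathbb Q$-mean of $H(m)$ is $M+O(\sqrt N)$, so its density on the window is at least $cN^{-1/2}$. Given $H(m)$ in the window, $N\Delta(\Lambda)$ and $Y_\Lambda$ are tight. Also $N^{-1/2}e^{NyE}\asymp e^{yM}$. Hence (11) gives $\mathbb E\mathcal X\ge ce^{yK}$, with $c$ independent of $K$.

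*Second moment.* On $\mathcal B$, distinct centres are a fixed distance apart. Thus pairs with overlap $|s|>1-\delta$ contribute at most $2\mathcal X$ to $\mathcal X^2$. By isolation, only pairs $m,m'$ with $|s|<\delta$ remain. We count them with the two-point Kac–Rice formula.

At a centre, $\det(\Lambda-W)$ is at most a constant times its minor on the orthogonal complement of the plane of $m,m'$. The two blocks of $W$ on this complement are GOE matrices, jointly independent of the values and gradients at both points. By Cauchy–Schwarz, the determinants contribute at most $Ce^{N\Phi(\Lambda)+N\Phi(\Lambda')}$. We choose $h=g$ in (10) and tilt by $e^{U+U'}$.

Let $b=\zeta''(0)$. Relative to the square of the one-point calculation, three factors appear, up to constants.

- The density of the overlap gives $\sqrt N(1-s^2)^{N/2}$.
- The gradients orthogonal to the plane give $(1-\zeta'(s)^2/\zeta'(1)^2)^{-N/2}$.
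- The expectation of $e^{U+U'}$ is taken with the two tangential derivatives in the plane set to zero.

For the last factor, orient each derivative towards the other point. They have variance $N\zeta'(1)$ and covariance $N(b+O(s))$. Each has covariance $N(bs(g+g_0)+O(s^2))$ with $U+U'$. Moreover,
$$\operatorname{Cov}(U,U')=\tfrac12Nbs^2(g+g_0)^2+O(N|s|^3).$$
Up to $O(N|s|^3)$, the three exponents therefore add up to
$$\begin{aligned}&\frac{Ns^2}2\Big[-1+\frac{b^2}{\zeta'(1)^2}+b(g+g_0)^2\Big(1-\frac{2b}{\zeta'(1)+b}\Big)\Big]\\&\qquad=-\frac{Ns^2}2\,\frac{1-bgg_0}{1+bgg_0}\,(1-bg^2)(1-bg_0^2).\end{aligned}\tag{13}$$
The condition $\Gamma''(q_{i-1})<0$ says that $bg_0^2<1$. So (13) is at most $-cNs^2$, and the integral over $s$ is bounded. The tilted joint density of $(H(m),H(m'))$ is at most $C/N$. Hence $\mathbb E\mathcal X^2\le Ce^{2yK}$ for $K\ge0$.

*Conclusion.* By the Paley–Zygmund inequality, $\mathcal X\ge ce^{yK}$ with probability bounded below. Discarding at most half of the points removes nearly antipodal pairs.

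Let $M^{(n)}$ be the largest average of $H$ over $n$ points with mutual overlaps at most $\delta$ in absolute value. It is convex in the couplings. For $K$ large it exceeds $M-K$ with probability bounded below. By Lemmas 4 and 5, $\max H-M$ is bounded above in probability. So (iii) shows that $M^{(n)}-M$ is tight.

Each point of the optimal $n$-tuple therefore has energy $M-O(1)$ in probability. By Lemma 5 it is arbitrarily close to a centre of at least the same energy. Running the argument with $\delta/2$ proves the lemma. ∎

## 5 Structure of the Gibbs Measure

We first show that almost every configuration has an ancestor of nearly maximal energy. Put
$$V(\sigma)=\max\{H(x):\ |x|^2=x\cdot\sigma=q_i-r\}.$$

**Lemma 7.** *For each $\varepsilon>0$ there is $c>0$ such that $\mathbb E\,G\{V\le N(E_*-\varepsilon)\}\le e^{-cN}$ for all $r$ close enough to $q_{i-1}$.*

*Proof.* By (ii) it suffices to treat $r=q_{i-1}$. After rescaling, that system is a regular model with $k-i+1$ steps, since its function (3) is a restriction of $\Gamma$. So we may assume $i=1$.

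*Barycentres.* This step is Subag's argument [10]. For $q\in(0,1)$, let $T(q)$ be the limit of $F/N$ for the band field at a fixed point with $|m|^2=q$, normalized as in (5). Using $\psi$ as a trial function in (2) and (1) gives
$$e(q)\le\frac12\int_0^q\Big(\xi''\psi+\frac1\psi\Big)dt\le F_*-T(q).\tag{14}$$
The first inequality is strict unless $q$ is a level, because the derivative of the functional in the direction $q-t$ is $\Gamma(q)/2$.

Call $\sigma^1,\dots,\sigma^n$ a *$q$-tuple* if their mutual overlaps are within $\rho$ of $q$, and let $\bar\sigma$ be their average. Fix $\eta>0$. We claim that, for $\rho$ small and then $n$ large, the $q$-tuples with
$$H(\bar\sigma)\le N(F_*-T(q)-\eta)\tag{15}$$
have exponentially small $G^{\otimes n}$-mass, with probability tending to one.

Take a $\rho$-net of the sphere $|m|^2=q$, with $(C/\rho)^N$ points. For each of them set
$$\Xi(m)=\frac1{\beta n}\log\int e^{\beta\sum_l(H(\sigma^l)-H(m))}\,d\sigma^1\cdots d\sigma^n,$$
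integrating over $q$-tuples with $|\bar\sigma-m|\le C\rho$. For $n\ge1/\rho$, the vectors $\sigma^l-m$ are orthogonal to $m$ and to each other up to $O(\rho)$. The gradient at $m$ contributes $\nabla H(m)\cdot(\bar\sigma-m)=O(\rho N)$, so $\mathbb E\,\Xi(m)\le N(T(q)+C\rho)$.

The field $n^{-1}\sum_l(H(\sigma^l)-H(m))$ has variance $O(\rho N)$. By Gaussian concentration, $\Xi-\mathbb E\,\Xi\le CN\sqrt{\rho\log(1/\rho)}$ on the whole net. The mass of (15) is then at most $(C/\rho)^Ne^{-\beta n\eta N/2}$, which proves the claim.

*A tilted measure.* Suppose that along a subsequence the expectation in the lemma is $e^{-o(N)}$. Let $G^*$ be proportional to
$$\exp\big(\beta H+s(NE_*-V)+h_N\big).$$
Here $h_N$ is the usual independent Ghirlanda–Guerra perturbation of strength $N^{1/3}$. Its supremum is $o(N)$.

Let $\mathcal A(s)$ be the mean logarithm of the normalization. Both $H(\sigma)$ and $V(\sigma)$ are $C\sqrt N$-Lipschitz in the couplings. Concentration therefore turns our assumption into $\mathcal A(s)-\mathcal A(0)\ge Ns\varepsilon-o(N)$, uniformly in $0\le s\le1$. Let $s=s_N\to0$ slowly. Convexity gives $\mathcal A'(s_N)\ge N\varepsilon/2$, and hence
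$$\mathbb E\,G^*\{V\le N(E_*-\varepsilon/4)\}\ge c.\tag{16}$$

The density of $G^*$ relative to $G$ is $e^{o(N)}$, so exponentially rare sets stay rare. The parameters of $h_N$ can be chosen so that $G^*$ satisfies the Ghirlanda–Guerra identities in the limit. Along a further subsequence, its overlap array converges to that of a Ruelle cascade with some overlap law $\mu^*$ on $[0,1]$ [18, Chapters 2 and 3].

*Identification of $\mu^*$.* If $q\in(0,1)$ lies in the support of $\mu^*$, then $q$-tuples have positive limiting probability. The claim about (15) gives $e(q)\ge F_*-T(q)$, so $q$ is a level by (14). The value $q=1$ is excluded because $G^*$ has density at most $e^{CN}$.

Let $H_p$ be the part of $H$ of degree $p$. Replace $\gamma_p$ by $(1+u)\gamma_p$ and keep $\psi$ as trial function in (1). This bounds the free energy by a smooth function of $u$, with equality at $u=0$. Chernoff's bound then shows that $H_p/N$ concentrates exponentially under $G$ at $\beta\gamma_p^2(1-\int t^pd\mu)$. On the other hand, Gaussian integration by parts under $G^*$ gives
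$$N^{-1}\mathbb E\langle H_p\rangle^*=\beta\gamma_p^2\big(1-\mathbb E\langle(\sigma^1\cdot\sigma^2)^p\rangle^*\big)+O(s_N).$$
So $\mu^*$ and $\mu$ have the same $p$-th moment for $k$ distinct values of $p$. The matrix $(q_l^p)$, with $1\le l\le k$, is invertible by Descartes' rule of signs. Hence $\mu^*=\mu$.

*Contradiction.* In this cascade, almost every first replica has positive conditional probability of being completed to a $q_1$-tuple. For finite $N$ this conditional probability converges in law, since its moments are probabilities of overlap events. By (16), the $q_1$-tuples with $V(\sigma^1)\le N(E_*-\varepsilon/4)$ thus have probability bounded below.

By (14) and the claim, some of them satisfy $H(\bar\sigma)\ge N(E_*-\eta)$. But $\bar\sigma$ is within $C\rho$ of a point allowed in the definition of $V(\sigma^1)$. For small $\eta$ and $\rho$ this is impossible. ∎

An approximate ancestor only fixes weights up to $e^{o(N)}$. To do better we let the radius of the ancestor vary, so that the configuration lies exactly on its slice. For $m\in\mathcal C(r')$, the *slice* is
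$$\Sigma_m=\{m+z:\ z\perp m,\ |z|^2=1-r'\}.$$
On it $H(m+z)=H(m)+B_m(z)$. Let $F_m$ and $G_m$ be the free energy and Gibbs measure of $B_m$, and put $X(m)=e^{\beta(H(m)+F_m)}$.

**Lemma 8.** *On $\mathcal B$, for every centre $m$ and every measurable set $S$ of configurations of $B_m$,*
$$(1-r)^{N/2}\int_{\operatorname{dist}(\sigma,m+S)\le N^{-1/2}}e^{\beta H}d\sigma\ge c\,X(m)\,G_m(S).\tag{17}$$
*Moreover, fix small $\delta,\eta>0$. For $r$ close enough to $q_{i-1}$ and every random function $0\le h\le1$,*
$$\mathbb E\,G(h)\le e^{-cN}+C\sqrt N\int_{|r'-q_i|\le\delta}dr'\ \mathbb E\sum_{\substack{m\in\mathcal C(r')\\H(m)\ge M-\eta N}}1_{\mathcal B}\min\Big\{1,\frac{X(m)}Z\Big\}\,G_m\big(h(m+\cdot)\big).\tag{18}$$

*Proof.* Let $\theta$ be the polar angle from $m$, let $\theta_0$ be its value on the slice, and let $d=N-i+1$. The density of $\theta$ is of order $\sqrt N\sin^{d-2}\theta$, and $(1-r)\sin^2\theta_0=1-r'$.

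Along a meridian near $\theta_0$, the second derivative of $\beta H+(d-2)\log\sin\theta$ is at least $-CN$. For $|t|\le N^{-1/2}$, the sum of the integrands at $\theta_0\pm t$ is therefore at least a constant times the integrand at $\theta_0$. This proves (17). In particular $X(m)\le CZ$.

Call $\sigma$ *covered* if it lies on the slice of one of the centres appearing in (18). We show that uncovered configurations have exponentially small mean mass.

Take $\varepsilon$ much smaller than $\delta^2$ and $\eta^2$. By Lemmas 5 and 7, we may assume that $\sigma$ is within $C\sqrt\varepsilon$ of $\Sigma_m$, for a centre $m\in\mathcal C(q_i)$ as in Lemma 5. On $\mathcal B$, the implicit function theorem continues $m$ to a curve of centres $m(r')$, on a fixed interval and with two bounded derivatives. Define
$$\phi(r')=\sigma\cdot\frac{m(r')}{|m(r')|}-\sqrt{r'-r}.$$
Differentiating the critical point equation gives
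$$\phi'(q_i)=\frac{\sigma\cdot(\Lambda-W)^{-1}v}{2a}-\frac1{2\sqrt a}.$$
We have $|\phi(q_i)|\le C\sqrt\varepsilon$. If $|\sigma\cdot(\Lambda-W)^{-1}v|\le\sqrt a/2$, then $\phi$ vanishes within $C\sqrt\varepsilon$ of $q_i$, and $\sigma$ is covered.

Project the remaining configurations on $\Sigma_m$ and use $X(m)\le CZ$. Their mass is at most
$$e^{C\sqrt\varepsilon N}\,G_m\{z:|z\cdot(\Lambda-W)^{-1}v|\ge\sqrt a/4\}.$$
In (9), $v$ is independent of the band, so the last factor has $L^2$ norm at most $e^{-c_2N}$, with $c_2$ independent of $\varepsilon$. The sum over centres with $H(m)\ge N(E_*-\varepsilon)$ thus has mean at most $e^{C\sqrt\varepsilon N-c_2N}$. This is exponentially small for small $\varepsilon$.

Finally, on $\mathcal B$ the slices move with bounded speed along every curve of centres. By the area formula, the covered part of $G(h)$ is at most
$$C\sqrt N\int dr'\sum_m\frac{X(m)}Z\,G_m(h(m+\cdot)).$$
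Since $X(m)/Z\le C$, this gives (18). ∎

## 6 The Model at Two Temperatures

We prove the three parts of Proposition 3 in turn, each by downward induction on $i$.

**Part (a).** For $i=k$ we have $\mathbb EZ=e^{\beta f_k(r)}$, and Markov's inequality applies.

Assume (a) at level $i$, and write $\hat F=F-f_i(r')$ for system $(i,r')$. Choose $p>1$ and $\theta>y=y_i$ with $p\theta<y_{i+1}$. Integrating the tail bound gives, for every real $w$,
$$\big\|\min\{1,e^{\beta(\hat F-w)}\}\big\|_p\le C\min\{1,e^{-\theta w}\}+e^{-cN/p}.\tag{19}$$

In system $(i-1,r)$, apply (18) with $h=1\{F\ge f_{i-1}(r)+t\}$. Put $u=H(m)-M$. On this event, (7) gives
$$X(m)/Z\le e^{\beta(u+\hat F_m-D(r')-t)}.$$
Now use (9) and (19). Choose $\eta<c/(2py)$, so that the last term of (19) remains exponentially small after integration over $u\ge-\eta N$. The main term is
$$C\sqrt N\int dr'\int du\ e^{-yu}\min\{1,e^{-\theta(t+D(r')-u)}\}\le Ce^{-yt}\sqrt N\int e^{-yD(r')}dr'\le Ce^{-yt}.\tag{20}$$
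This is (a) at level $i-1$.

**Part (b).** For $i=k$ we use a planting argument, as in [13]. Rescale to the unit sphere, call the mixture $\zeta$, and let $\bar Z=Z/\mathbb EZ$. Under the law $\hat{\mathbb P}=\bar Z\,\mathbb P$, the field has an added mean $N\beta\zeta(\sigma\cdot\sigma^*)$, with $\sigma^*$ uniform. Given the field, $\sigma^*$ is a Gibbs sample.

Split $\bar Z$ according to $s=\sigma\cdot\sigma^*$. The part $|s|\le\delta$ has $\hat{\mathbb P}$-mean at most
$$C\sqrt N\int_{-\delta}^\delta e^{N\beta^2\zeta(s)}(1-s^2)^{N/2}ds.$$
This is bounded for small $\delta$, because $\Gamma''(q_k)<0$ means $\beta^2\zeta''(0)<1$.

On a latitude with $w=|s|>\delta$, the mixture is $\zeta(s^2+(1-s^2)t)-\zeta(s^2)$. Use in (1) the point mass at $w/(1+w)$. The exponential rate of this latitude in $\bar Z$ is then at most
$$\tfrac12\big[\beta^2\zeta(w)+w+\log(1-w)\big]=\tfrac12\beta^2\,\Gamma(q_k+(1-q_k)w)+o(1)<0 .$$
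A finite net of latitudes suffices, and latitudes near $\pm1$ are negligible by their volume.

So $\hat{\mathbb P}(\bar Z\le K)\ge3/4$ for some $K$. Since $\hat{\mathbb P}(\bar Z\le\eta)\le\eta$ for every $\eta$, we get $\mathbb P(\bar Z\ge1/4)\ge1/(2K)$. By (iii), $\log\bar Z$ is tight under $\mathbb P$.

The same splitting shows that $\langle(\sigma^1\cdot\sigma^2)^2\rangle\to0$ under $\hat{\mathbb P}$. By tightness this also holds under $\mathbb P$. Since $\langle(\sigma\cdot x)^2\rangle\le\langle(\sigma^1\cdot\sigma^2)^2\rangle^{1/2}$ for $|x|\le1$, we obtain
$$\inf_{|x|\le1}G\{|\sigma\cdot x|\le\varepsilon\}\to1\quad\text{in probability}.\tag{21}$$
This proves (b) for $i=k$.

Assume (b) at level $i$, and take $r'=q_i$. Lemma 6 supplies $n$ nearly orthogonal centres with $H(m)\ge M-K$. Their Gram matrix has norm at most $1+n\delta$. For large $n$ and small $\delta$, every $|x|\le1$ therefore satisfies $|m\cdot x|\le\varepsilon/3$ for one of them.

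By (9), the expected number of centres with $H(m)\ge M-K$ whose band has $Z^{\varepsilon/3}\le\eta e^{\beta f_i(q_i)}$ is at most
$$Ce^{yK}\,\mathbb P\big(Z^{\varepsilon/3}\le\eta e^{\beta f_i(q_i)}\big)^{1/2}.$$
This is small for small $\eta$. When there is no such centre, (17) with $S=\{|z\cdot x|\le\varepsilon/3\}$ gives $Z^\varepsilon\ge c\eta e^{-\beta K}e^{\beta f_{i-1}(r)}$. This is (b) at level $i-1$.

**Part (c).** For $i=j$, the mass in question is at least $\tilde Z^\varepsilon/\tilde Z$. So (c) follows from (a) and (b) at $\tilde\beta$.

Assume (c) at level $i\le j$. Since $\psi=\tilde\psi$ on $[0,q_j]$, *the two temperatures have the same centres and the same $M_i$*. In system $(i-1,r)$, parts (a) and (b) show that the event
$$F\ge f_{i-1}(r)-K,\qquad\tilde F\le\tilde f_{i-1}(r)+K$$
has probability close to one for large $K$. Let $h(\sigma)$ be the indicator that this event holds and that the mass in (c) is at most $\eta_0$. We must show that $\limsup_N\mathbb E\,G(h)\to0$ as $\eta_0\to0$.

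Apply (18) and (9). Up to exponentially small terms, the integrand is dominated by that of (20) with $t=-K$. By (7), the latter has a fixed integrable majorant in the variables $u$ and $\sqrt N(r'-q_i)$. With an arbitrarily small error we may therefore restrict both variables to $[-L,L]$.

In this range $\tilde D(r')\le CL^2$. For $\sigma=m+z$ and $\tilde\sigma=m+\tilde z$ we have $\sigma\cdot\tilde\sigma=a+z\cdot\tilde z$, with $a\to q_i-q_{i-1}$. So (17) at $\tilde\beta$ gives
$$\begin{aligned}&\tilde G\{\tilde\sigma:|\sigma\cdot\tilde\sigma-(q_j-q_{i-1})|\le\varepsilon\}\\&\qquad\ge c(K,L)\,e^{\tilde\beta(\tilde F_m-\tilde f_i(r'))}\,\tilde G_m\{\tilde z:|z\cdot\tilde z-(q_j-q_i)|\le\varepsilon/2\}.\end{aligned}\tag{22}$$

In (9) the band is a copy of system $(i,r')$, and $z$ is drawn from its Gibbs measure at $\beta$. The exponential in (22) is $\gtrsim1$ by (b). The last factor is $\gtrsim1$ by the induction hypothesis. Both bounds are uniform over the range of $r'$. Hence the $G_m$-mass of those $z$ for which the right side of (22) is at most $\eta_0$ tends to zero in $L^p$, as $N\to\infty$ and then $\eta_0\to0$. This proves (c).

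It remains to prove the last assertion of Theorem 1. If $q_j$ is the highest level at $\tilde\beta$, then (21) makes the mass at level $j$ tend to one for every $\varepsilon$. None of the constants in the induction step for (c) depends on $\varepsilon$. So $\liminf_N\mathbb P(|\sigma\cdot\tilde\sigma-q_j|\le\varepsilon)$ has a positive lower bound independent of $\varepsilon$, and every limit law has an atom at $q_j$. ∎

## 7 Conclusion

We have proved that mixed mean-field spin glasses can be non-chaotic in temperature. In a regular spherical model with $k$ steps, the $k$ temperatures (4) are mutually correlated. A typical configuration at one of them has overlap near $q_j$ with a non-vanishing fraction of the Gibbs measure at another, where $q_j$ is the Edwards–Anderson parameter of the warmer system. This realizes the shared tree of states proposed in [2], with no expansion near the critical temperature.

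The correlation does not come from homogeneity. It survives every small change of the mixture, provided the second temperature is adjusted according to (4). For generic mixtures, chaos returns as soon as that temperature is moved slightly.

We have not computed the full distribution of the overlap between the two temperatures. The conjecture of [9] for continuous RSB, where (4) would give a whole interval of temperatures, is also not settled here. Our proof uses $\Gamma''<0$ in (7), in (13) and in the definition of a centre, and this condition fails in that case.

## Appendix

Spherical models with two steps were predicted by Crisanti and Leuzzi and established at zero temperature by Auffinger and Zeng [19]. Aronow and Lopatto [20] constructed non-degenerate solutions with any number of steps for Ising spins. Here we give the spherical examples at positive temperature that we need.

*Existence.* Fix $0<q_1<\dots<q_k<1$ and $\beta=1$. Put
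$$K_0(t)=-t-\log(1-t)=\sum_{p\ge2}\frac{t^p}p,\qquad\pi(t)=t^2\prod_{l=1}^k(t-q_l)^2 .$$
Choose $\alpha>0$ so small that $K_0-\alpha\pi$ has positive coefficients in all degrees $p\ge2$. Let $\xi$ be its truncation at a large degree $n$. Let $\mu$ give mass $\eta$ to each of $q_1,\dots,q_k$ and the remaining mass to $0$.

As $n\to\infty$ and $\eta\to0$, the function (3) tends to $-\alpha\pi$ in $C^2$ on compact subsets of $[0,1)$. By Hermite interpolation, a vanishing correction to the coefficients of $t^2,\dots,t^{2k+1}$ makes $\Gamma(q_l)=\Gamma'(q_l)=0$ for all $l$. These coefficients stay positive.

Fix $b\in(q_k,1)$. Since $\pi''>0$ at $0$ and at each $q_l$, we get $\Gamma''<0$ at these points and $\Gamma<0$ elsewhere on $[0,b]$. On $[b,1)$, the inequality $\psi\le1-t$ gives $\Gamma\le-\alpha\pi+o(1)<0$. So $\mu$ is the Parisi measure, and $(\xi,1)$ is regular with the prescribed levels.

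*Openness.* Let $(\xi^n,\beta^n)$ converge to a regular pair, the mixtures converging in the norm $\sum2^p|\gamma_p^2-\tilde\gamma_p^2|$. The bound $\Gamma\le\xi(1)-K_0/\beta^2$ keeps all maximizers of $\Gamma^n$ away from $1$. Any weak limit of the Parisi measures $\mu^n$ satisfies the criterion (3), so it equals $\mu$. Hence $\Gamma^n\to\Gamma$ locally in $C^2$.

For large $n$, the maximizers of $\Gamma^n$ lie near the levels. By strict concavity there is at most one near each level, and the one near $0$ can only be $0$ itself. By weak convergence, $\mu^n$ has positive mass near every level. Thus $(\xi^n,\beta^n)$ is regular with $k$ steps, and its levels and slopes converge to those of $(\xi,\beta)$.
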